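\documentclass[10pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{thmno}{Theorem}
\newtheorem*{propo}{Proposition}
\newtheorem*{conjectureno}{Conjecture}
\theoremstyle{definition}
\newtheorem{recall}[lemma]{Recollection}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\E}[1]{\mathbf{E}_{#1}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Br}{\mathrm{Bar}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\mmod}{/\!\!/}
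\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}

\title[Moore spectra and $\E{n}$-structures]{Moore spectra, $\E{n}$-structures, and descent along the James filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how commutative a multiplication on the Moore spectrum $S/p^q$ can be. We prove that $S/p^q$ is never an $\E{2q-1}$-ring, and that it is an $\E{2q-2}$-ring if $p\geq q+2$. For each $q$, this answers the question at all but finitely many primes. At every odd prime we construct $\E{n}$-structures with $n$ about $2q(1-p^{-1}-p^{-2})$, where Burklund's theorem gives $n=q-1$. Both halves of the proof change the base ring. The multiplications are built over a free $\E{\infty}$-ring, and the obstruction comes from descending from connective K-theory along the James filtration, in a way that resembles Devalapurkar's topological Sen operator.
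\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}

Let $p$ be a prime and let $q\geq 1$. The ring $\Z/p^q$ is commutative, but little of this structure survives on the Moore spectrum $S/p^q$. It is classical that $S/p$ is not even an $\E{1}$-ring \cite{Tod68, Koc72, Ang08}. Bhattacharya \cite{Bha22} and Bhattacharya--Kitchloo \cite{BK22} showed that more and more associativity is available as $q$ grows. Burklund \cite{Bur22} then proved that $S/p^q$ is an $\E{q-1}$-ring for odd $p$, and that $S/2^q$ is an $\E{n}$-ring for $q\geq \frac32(n+1)$. This leaves the problem of finding the number
$$n(p,q)=\sup\{n\geq 0 \mid S/p^q \text{ admits the structure of an } \E{n}\text{-ring}\}.$$
To our knowledge, Burklund's lower bound has not been improved, and $n(p,q)$ has not been determined for any odd $p$ and $q\geq 2$.

Our main result solves this problem as soon as $p\geq q+2$. The answer is twice Burklund's bound.

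\begin{thmno}[Corollary \ref{main}]
If $p\geq q+2$, then $S/p^q$ admits the structure of an $\E{n}$-ring if and only if $n\leq 2q-2$.
\end{thmno}

For example, $S/p^2$ is an $\E{2}$-ring but not an $\E{3}$-ring for $p\geq 5$. The theorem combines two estimates, each of which holds more generally. The upper bound needs no hypothesis.

\begin{thmno}[Theorem \ref{upper}]
For every prime $p$ and every $q\geq 1$, the spectrum $S/p^q$ does not admit the structure of an $\E{2q-1}$-ring.
\end{thmno}

The lower bound is not specific to the sphere. For odd $p$, put
$$\sigma_p=2-\frac{2}{p}-\frac{2}{p^2}.$$

\begin{thmno}[Theorem \ref{lower}]
Let $p$ be odd, let $R$ be a $p$-local $\E{\infty}$-ring, and let $v\in\pi_0R$. If $n$ is even and $n+\frac2p\leq \sigma_p q$, then $R/v^q$ admits the structure of an $\E{n}$-$R$-algebra.
\end{thmno}

For all odd $p$ we therefore have
\begin{equation}\label{bounds}
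2q-2\left\lceil \frac{pq+p+q}{p^2}\right\rceil\ \leq\ n(p,q)\ \leq\ 2q-2.
\end{equation}
The left-hand side exceeds $q-1$ whenever $p\geq 5$ and $q\geq 2$, and also when $p=3$ and $q\geq 14$.

Our approach has a parallel in Devalapurkar's work \cite{Dev23} on the topological Sen operator, which does not consider Moore spectra. There one replaces the sphere by a larger base ring, over which $\THH$ becomes polynomial on an even class. The failure of the answer to descend to the sphere is recorded by an operator $\theta^j\mapsto jp\,\theta^{j-1}$. The ring spectra involved are compared with Thom spectra over loop spaces, so that this failure can be read from unstable homotopy theory: from the James filtration, and from the Cohen--Moore--Neisendorfer map. Our arguments for $\E{n}$-structures also change the base ring.

For the lower bound, the new base is the free $\E{\infty}$-ring on $v$. It is graded, and its quotient by $v^q$ is so highly connected in each weight that all obstruction groups vanish.

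For the upper bound, the new base is $\ku$. An $\E{2q-1}$-structure on $S/p^q$ provides a $2q$-fold delooping of the group of units congruent to $1$ modulo $p^q$. Over $\ku$ this delooping has only even homotopy groups, so it receives a map from the James construction $J_{p-1}(S^{2q})$. In a range of dimensions, $J_{p-1}(S^{2q})$ agrees $p$-locally with $QS^{2q}$. This forces a power operation on the unit $1+p^q$ to vanish, and a calculation on a lens space shows that it does not. For $q=1$, the same conclusion can be read directly from the Sen operator on $\THH(\FF_p)$; see Remark \ref{sen}.

\subsection{Some complements}

We do not determine $n(p,q)$ when $q\geq p-1$, apart from the classical case $q=1$. In particular, we do not decide whether $S/9$ is an $\E{2}$-ring. At $p=2$ we prove only the upper bound, and we say nothing about whether $S/4$ is an $\E{1}$-ring. We expect:

\begin{conjectureno}
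The equality $n(p,q)=2q-2$ holds for all odd $p$ and all $q$.
\end{conjectureno}

The Cohen--Moore--Neisendorfer theorem gives a weak form of this at every odd prime.

\begin{propo}[Proposition \ref{retract}]
For odd $p$, the spectrum $S/p^q$ is a unital retract of an $\E{2q-1}$-ring.
\end{propo}

So no primary operation can disprove the conjecture. The proposition also shows that Theorem \ref{upper} cannot be proved with primary operations alone.

Several ingredients below are borrowed. Building a quotient ring by graded cell attachments is Burklund's method \cite{Bur22}; see also \cite{HW22, GKRW}. What we add is the choice of base ring and a $p$-local bound on the dimensions of the cells. Our connectivity estimate is a form of the improved homological stability of symmetric groups away from $2$, as in \cite{KM15}, and is read off from \cite{CLM76}. The spaces of \S\ref{units} are deloopings of the orientation spaces of \cite{ACB19}. Applying the $p$th power operation to an integer in order to rule out a ring structure is familiar from \cite{MNN15}.

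\subsection{Conventions}

We work with $\infty$-categories as in \cite{Lur17}. We write $S$ for the sphere spectrum, $S_{(p)}$ for its localization, and $S_p$ for its completion. Gradings are by $\NN$ and are called \emph{weights}; $N(r)$ denotes $N$ placed in weight $r$. For a real number $c$, a spectrum is \emph{$c$-connective} if $\pi_i=0$ for $i<c$. A $p$-local spectrum is of \emph{finite type} if it is bounded below and its homotopy groups are finitely generated over $\Z_{(p)}$.

\section{Construction of $\E{n}$-structures}

In this section $p$ is odd, all spectra are $p$-local, and $n\geq 2$ is even.

\subsection{Review of $\E{n}$-cells}

\begin{recall}\label{cells}
Let $\cV$ be a graded $\E{\infty}$-ring, and let $A$ be a graded $\E{n}$-$\cV$-algebra with $A_0=\cV_0$. Given $r\geq 1$ and a map of $\cV_0$-modules $s\colon N\to A_r$, let $A\mmod s$ be the pushout of $\E{n}$-$\cV$-algebras
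$$A\longleftarrow \mathrm{Free}_{\E{n}}(\cV\otimes_{\cV_0}N(r))\longrightarrow \cV,$$
where the maps are induced by $s$ and by $0$. We say that $A\mmod s$ is obtained by attaching a cell of weight $r$. We use the following standard facts; see \cite{GKRW}.
\begin{enumerate}
\item The map $A\to A\mmod s$ is an equivalence in weights $<r$, and $(A\mmod s)_r\simeq\cofib(s)$. If $\cV$, $A$ and $N$ are connective and of finite type in each weight, then so is $A\mmod s$.
\item A graded $\E{n}$-$\FF_p$-algebra $E$ with $E_0=\FF_p$ is canonically augmented. Write $Q(E)$ for its derived indecomposables. Attaching a cell of weight $r$ changes $Q(E)$ only in weight $r$.
\item If a map $E'\to E$ of such algebras is an equivalence in weights $<r$, then
$$\cofib(Q(E')\to Q(E))_r\simeq\cofib(E'_r\to E_r).$$
Indeed, in weight $r$ the terms of arity $\geq 2$ in the bar resolution involve only smaller weights.
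\item The augmentation ideal of the $n$-fold bar construction $\Br^n(E)$ is equivalent to $\Sigma^nQ(E)$ \cite{BM11}, \cite[\S 13]{GKRW}.
\end{enumerate}
\end{recall}

\begin{recall}\label{cartan}
Give $z$ degree $0$ and weight $1$. The weight $r$ part of $\Br^{m}(\FF_p[z])$ is the complex of reduced chains on the quotient of symmetric products $\mathrm{SP}^r(S^m)/\mathrm{SP}^{r-1}(S^m)$. Its cohomology has a basis indexed by the monomials of weight $r$ in Cartan's generators of the free graded-commutative algebra $H^*(K(\Z,m);\FF_p)$ \cite{Car55, Mil69}. One generator is the fundamental class $\iota$, of weight $1$. Each of the others is obtained from $\iota$ by applying $j\geq 1$ operations $\beta^\epsilon P^s$ in succession, each to a class of degree $>2s$, and has weight $p^j$.
\end{recall}

\begin{lemma}\label{dimension}
Let $E=\FF_p\oplus\Sigma\FF_p(1)$ be the trivial square-zero extension. For $r\geq 1$, the homotopy of $Q(E)_r$ is concentrated in degrees $\leq (n+\frac2p)(r-1)+1$.
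\end{lemma}

\begin{proof}
A graded $\E{n}$-$\FF_p$-algebra which is $\FF_p$ in weight $0$ and vanishes in weights $\geq 2$ is the truncation of the free algebra on its weight $1$ part. Hence $E\simeq\Br(\FF_p[z])$, and $\Br^n(E)\simeq\Br^{n+1}(\FF_p[z])$. We apply Recollection \ref{cartan} with $m=n+1$.

A generator $\beta^\epsilon P^s\iota$ has $2s\leq n$, so its degree is at most
$$(n+1)+n(p-1)+1=(n+\tfrac2p)\,p.$$
Applying $\beta^\epsilon P^s$ to a class of degree $d>2s$ gives a class of degree at most $d+(d-1)(p-1)+1\leq pd$. So every generator other than $\iota$ has degree at most $n+\frac2p$ times its weight. Since $n$ is even, $\iota$ has odd degree and occurs at most once in a monomial. A monomial of weight $r$ therefore has degree at most $(n+\frac2p)(r-1)+n+1$. Now desuspend $n$ times, using Recollection \ref{cells}(4).
\end{proof}

\subsection{A connectivity criterion}

\begin{prop}\label{criterion}
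Let $\cV$ be a graded $\E{\infty}$-ring with $\cV_0=S_{(p)}$ which is connective and of finite type in each weight. Let $x\in\pi_0\cV_1$, and let $M=\cofib(x\colon\cV(1)\to\cV)$. Suppose that $M_r$ is $(n+\frac2p)(r-1)$-connective for every $r\geq 2$. Then $M$ admits the structure of a graded $\E{n}$-$\cV$-algebra with unit $\cV\to M$.
\end{prop}

\begin{proof}
We construct graded $\E{n}$-$\cV$-algebras $A^{1}\to A^{2}\to\cdots$ and a map $M\to A^1$ of $\cV$-modules under $\cV$, with the following properties:
\begin{itemize}
\item $A^{r}$ is obtained from $\cV$ by attaching cells of weight $\leq r$;
\item $A^r$ is connective and of finite type in each weight;
\item the composite $M\to A^{r}$ is an equivalence in weights $\leq r$.
\end{itemize}
The colimit is then the required algebra. Take $A^1=\cV\mmod x$. The tautological nullhomotopy of $x$ gives $M\to A^1$, and this is an equivalence in weights $\leq 1$ by Recollection \ref{cells}(1).

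Let $r\geq 2$, suppose that $A^{r-1}$ has been constructed, and form the cofiber sequence
\begin{equation}\label{obstruction}
M_r\longrightarrow A^{r-1}_r\longrightarrow C\xrightarrow{\ \partial\ }\Sigma M_r.
\end{equation}
The spectrum $C$ is connective and of finite type. We first compute its homology.

Base change along $\cV\to\cV_0\to\FF_p$, and put $E'=\FF_p\otimes_\cV A^{r-1}$. We have $\FF_p\otimes_\cV M\simeq\FF_p\oplus\Sigma\FF_p(1)$, and the cofiber of $M\to A^{r-1}$ is concentrated in weights $\geq r$. Therefore
$$E'_0=\FF_p,\qquad E'_1\simeq\Sigma\FF_p,\qquad E'_w=0\ \ (1<w<r),\qquad E'_r\simeq\FF_p\otimes C.$$
Truncation to weights $\leq 1$ gives a map of $\E{n}$-algebras $E'\to E$, where $E$ is as in Lemma \ref{dimension}. This map is an equivalence in weights $<r$. Since $E'$ is built from cells of weight $<r$, we have $Q(E')_r=0$. Recollection \ref{cells}(3) then gives
$$\Sigma\,\FF_p\otimes C\simeq Q(E)_r.$$
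By Lemma \ref{dimension}, $H_i(C;\FF_p)=0$ for $i>(n+\frac2p)(r-1)$. As $C$ is of finite type, it has a $p$-local cell structure with all cells in dimensions $\leq(n+\frac2p)(r-1)$.

By hypothesis, $\pi_i\Sigma M_r=0$ in all these dimensions. So the map $\partial$ of \eqref{obstruction} is null, and we may choose a section $s\colon C\to A^{r-1}_r$. Put $A^r=A^{r-1}\mmod s$. The map $M_r\to\cofib(s)\simeq A^r_r$ is an equivalence, and smaller weights are unchanged. This completes the induction.
\end{proof}

\subsection{Quotients of the free $\E{\infty}$-ring}

Let $\cR$ be the free $p$-local $\E{\infty}$-ring on a class $v$ of degree $0$ and weight $1$. Thus $\cR_w=S_{(p)}[B\Sigma_w]$.

\begin{recall}\label{dyer-lashof}
By \cite[Part I, \S 4]{CLM76}, $H_*(\cR;\FF_p)$ is a free graded-commutative algebra. One generator is $v$. Each of the others is obtained from $v$ by applying $j\geq1$ Dyer--Lashof operations $\beta^\epsilon Q^s$ in succession, each to a class of degree $<2s$, and has weight $p^j$.
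\end{recall}

\begin{lemma}\label{stability}
For $w\geq 1$, the spectrum $(\cR/v)_w$ is $(\sigma_pw-1)$-connective.
\end{lemma}

\begin{proof}
The homology of $\cR/v$ has as a basis the monomials in the generators other than $v$. Among the generators of weight $p$, the class $\beta Q^1v$ has degree $2p-3>\sigma_pp-1$. All the others have degree at least $2p-2>\sigma_pp$.

Applying $\beta^\epsilon Q^s$ to a class of degree $d<2s$ gives a class of degree at least
$$d+(d+1)(p-1)-1=p(d+1)-2.$$
The generators of weight $p^2$ therefore have degree at least $p(2p-2)-2=\sigma_pp^2$. Since $p(d+1)-2\geq pd$, the generators of weight $p^j$ have degree at least $\sigma_pp^j$ for all $j\geq 2$.

Thus every generator except $\beta Q^1v$ has degree at least $\sigma_p$ times its weight. The exception has odd degree, so it occurs at most once in a monomial. Hence $H_i((\cR/v)_w;\FF_p)=0$ for $i<\sigma_pw-1$. The lemma follows because $(\cR/v)_w$ is of finite type.
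\end{proof}

\begin{theorem}\label{lower}
Let $p$ be odd, let $R$ be a $p$-local $\E{\infty}$-ring, and let $v\in\pi_0R$. If $n$ is even and $n+\frac2p\leq\sigma_pq$, then $R/v^q$ admits the structure of an $\E{n}$-$R$-algebra.
\end{theorem}

\begin{proof}
We may assume $n\geq 2$. Define a graded $\E{\infty}$-ring $\cV$ by $\cV_r=\cR_{qr}$, and let $x=v^q\in\pi_0\cV_1$. For $r\geq 2$, the spectrum $(\cV/x)_r$ is the cofiber of $v^q\colon\cR_{q(r-1)}\to\cR_{qr}$. It has a finite filtration with quotients $(\cR/v)_w$ for $q(r-1)<w\leq qr$. Since $\sigma_p>1$, these $w$ satisfy
$$\sigma_pw-1\ \geq\ \sigma_pq(r-1)+\sigma_p-1\ >\ (n+\tfrac2p)(r-1).$$
By Lemma \ref{stability} and Proposition \ref{criterion}, $\cV/x$ is a graded $\E{n}$-$\cV$-algebra. Forget the grading, and base change along the $\E{\infty}$-map $\cV\to\cR\to R$ classifying $v\in\pi_0R$.
\end{proof}

\begin{remark}\label{arithmetic}
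For $n=2q-2j$, the hypothesis of Theorem \ref{lower} reads $jp^2\geq pq+p+q$. Taking $R=S_{(p)}$ and $v=p$ gives the lower bound in \eqref{bounds}. The value $j=1$ is allowed exactly when $q(p+1)\leq p(p-1)$, that is, when $q\leq p-2$.
\end{remark}

\section{The obstruction to descent}

In this section $p$ is any prime. Our goal is the following result.

\subsection{Statement of the obstruction}

\begin{theorem}\label{upper}
For every $q\geq 1$, the spectrum $S/p^q$ does not admit the structure of an $\E{2q-1}$-ring.
\end{theorem}

\begin{corollary}\label{main}
If $p\geq q+2$, then $S/p^q$ admits the structure of an $\E{n}$-ring if and only if $n\leq 2q-2$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{upper} with Theorem \ref{lower} and Remark \ref{arithmetic}.
\end{proof}

\begin{notation}
Until the end of the proof of Theorem \ref{upper}, suppose that $A$ is an $\E{2q-1}$-ring whose underlying spectrum is $S/p^q$. The additive group $\pi_0A$ is cyclic, so it is generated by $1$. Hence there is a cofiber sequence $S\xrightarrow{p^q}S\to A$ whose second map is the unit.

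Put $R=\ku\otimes S_p$ and $R'=\ku\otimes\Z\otimes S_p$. There is a commutative square of $\E{\infty}$-rings
\begin{equation}\label{square}
\begin{CD}
S_p @>>> R\\
@VVV @VVV\\
\Z_p @>>> R'.
\end{CD}
\end{equation}
Write $\overline{R}=R\times_{R'}\Z_p$ for the pullback, and put $u=1+p^q$.
\end{notation}

\subsection{Delooping the units congruent to $1$}\label{units}

\begin{construction}
Let $T$ be one of the four rings in \eqref{square}, so that $\pi_0T=\Z_p$. Let $\GL_1^+T\subseteq\GL_1T$ be the union of the components indexed by $1+p\Z_p$, and put
$$G(T)=B^{2q}\GL_1^+T.$$
Since $T\otimes A$ is an $\E{2q-1}$-$T$-algebra, the slice category $(\mathrm{Mod}_T)_{/T\otimes A}$ is $\E{2q-1}$-monoidal \cite[\S 2.2.2]{Lur17}. Let $\cB(T)$ be the component of the unit object $T\to T\otimes A$ in its maximal subgroupoid. This is a connected $\E{2q-1}$-space, and we put
$$Y(T)=B^{2q-1}\cB(T).$$
Forgetting the map to $T\otimes A$ defines an $\E{2q-1}$-map $\cB(T)\to B\GL_1T$. On $\pi_1$ its image lies in $1+p^q\Z_p$. So it lifts to $B\GL_1^+T$, and deloops to a map $Y(T)\to G(T)$. All of this is natural in $T$, by base change.
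\end{construction}

\begin{lemma}\label{Y}
\leavevmode
\begin{enumerate}
\item There is a natural fiber sequence
$$\Omega^{2q}Y(T)\longrightarrow\GL_1^+T\longrightarrow\Omega^\infty(T\otimes A),$$
where the fiber is taken over $1$.
\item The space $Y(T)$ is $(2q-1)$-connected and $p$-local. We have $\pi_{2q}Y(T)=1+p^q\Z_p$, and $\pi_{2q+i}Y(T)\cong\pi_iT$ for $i>0$.
\item The spaces $Y(\Z_p)$ and $Y(R')$ are infinite loop spaces. The square formed by them and by $G(\Z_p)$ and $G(R')$ is a square of infinite loop spaces.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\Omega^{2q}Y(T)=\Omega\cB(T)$ is the space of automorphisms of $T$ over $T\otimes A$, which gives (1). The fiber of $\Omega^\infty T\to\Omega^\infty(T\otimes A)$ over $1$ is $\Omega^\infty T$, mapping by $a\mapsto 1+p^qa$. This gives (2).

For (3), the $\E{2q-1}$-$\Z_p$-algebra $\Z_p\otimes A$ is discrete, so it is the commutative ring $\Z/p^q$. Hence $\Z_p\otimes A$ and its base change $R'\otimes A$ are $\E{\infty}$-algebras. The two slice categories are then symmetric monoidal, compatibly with base change and with the forgetful functors.
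\end{proof}

We thus have two separate advantages over the sphere. The space $Y(R)$ has homotopy only in even degrees, and $Y(R')$ is an infinite loop space. The James construction lets us use both at once.

\subsection{The James filtration}

Let $J$ be the $p$-localization of the James construction $J_{p-1}(S^{2q})$. It has one cell in each of the dimensions $0,2q,4q,\dots,2q(p-1)$.

Suppose that $X$ is a pointed complex, $h\in\widetilde\pi^0(X)$ is a stable cohomotopy class, and $a\in\pi_{2q}W$ for an infinite loop space $W$. We write $a\cdot h\colon\Sigma^{2q}X\to W$ for the stable composite of $h$ and $a$. This is natural for infinite loop maps.

\begin{lemma}\label{james}
Let $X$ be a pointed finite complex of dimension $<2q(p-1)$, and let $h\in\widetilde\pi^0(X)$. There is a map $\phi\colon\Sigma^{2q}X\to J$ with the following property. For every $p$-local infinite loop space $W$ and every pointed map $f\colon J\to W$,
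$$f\circ\phi\simeq(f|_{S^{2q}})\cdot h.$$
\end{lemma}

\begin{proof}
Consider the $p$-localization of the composite
$$\gamma\colon J_{p-1}(S^{2q})\to\Omega S^{2q+1}\to QS^{2q}.$$
In degrees $<2qp$, the mod $p$ homology of $QS^{2q}$ is spanned by the powers $1,x,\dots,x^{p-1}$ of the bottom class \cite{CLM76}. So $\gamma$ is a mod $p$ homology isomorphism in these degrees, and is therefore $p$-locally $(2qp-1)$-connected. Since $\dim\Sigma^{2q}X\leq 2qp-1$, the map $\Sigma^{2q}X\to QS^{2q}$ representing $h$ compresses to a map $\phi\colon\Sigma^{2q}X\to J$.

View $\gamma$ as a $p$-local stable cohomotopy class of $J$. Its cup power $\gamma^r$ has degree $r!$ on the cell of dimension $2qr$. Hence
$$(\gamma,\gamma^2,\dots,\gamma^{p-1})\colon\Sigma^\infty J\longrightarrow\bigoplus_{r=1}^{p-1}S^{2qr}_{(p)}$$
is an equivalence. Cup products vanish on a suspension. So under this equivalence $\Sigma^\infty\phi$ has components $(h,0,\dots,0)$, and the inclusion $j\colon S^{2q}\to J$ has components $(1,0,\dots,0)$. Thus $\Sigma^\infty\phi\simeq\Sigma^\infty j\circ h$. The lemma follows, because a map into an infinite loop space depends only on the suspension spectrum of the source.
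\end{proof}

Regard $u$ as an element of $\pi_{2q}G(S_p)$. For connected $X$, the map $u\cdot h\colon\Sigma^{2q}X\to G(S_p)$ is adjoint to a pointed map $X\to\GL_1^+S_p$. This is a unit of the ring $S_p^0(X)$, which we also denote by $u\cdot h$.

\begin{prop}\label{divisible}
Let $X$ be a connected pointed finite complex of dimension $<2q(p-1)$, and let $h\in\widetilde\pi^0(X)$. Then the image of $u\cdot h-1$ in the reduced cohomology group $\overline{R}{}^0(X,\ast)$ is divisible by $p^q$.
\end{prop}

\begin{proof}
Form the homotopy pullbacks
\begin{align*}
P&=Y(R)\times_{Y(R')}Y(\Z_p), & \overline G&=G(R)\times_{G(R')}G(\Z_p),\\
U&=G(R)\times_{G(R')}Y(\Z_p), & V&=G(R)\times_{G(R')}Y(R').
\end{align*}
By Lemma \ref{Y}(3), the maps $V\leftarrow U\to\overline G$ are maps of $p$-local infinite loop spaces. There is also a natural map $Y(R)\to V$. Since $U\simeq V\times_{Y(R')}Y(\Z_p)$, we have
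$$P\simeq Y(R)\times_VU,$$
and the composite $P\to U\to\overline G$ is the natural map.

The element $u\in\pi_{2q}Y(S_p)$ maps to $\pi_{2q}P$. Write $u_R$, $u_U$ and $u_V$ for its further images in the homotopy of $Y(R)$, $U$ and $V$. By Lemma \ref{Y}(2), the odd homotopy groups of $Y(R)$ vanish. So $u_R$ extends to a map $f\colon J\to Y(R)$.

Let $\phi$ be as in Lemma \ref{james}, and consider the two maps
$$f\circ\phi\colon\Sigma^{2q}X\to Y(R),\qquad u_U\cdot h\colon\Sigma^{2q}X\to U.$$
The image of the second in $V$ is $u_V\cdot h$, because $U\to V$ is an infinite loop map. The image of the first in $V$ is also $u_V\cdot h$, by Lemma \ref{james} applied to the composite $J\to Y(R)\to V$. Hence $u_U\cdot h$ lifts to $P$. Its image in $\overline G$ is the image of $u\cdot h\colon\Sigma^{2q}X\to G(S_p)$.

Now take adjoints. The functor $-\otimes A$ preserves pullbacks, so Lemma \ref{Y}(1) gives a fiber sequence
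$$\Omega^{2q}P\longrightarrow\Omega^{2q}\overline G\longrightarrow\Omega^\infty(\overline R\otimes A),$$
in which $\Omega^{2q}\overline G$ is a union of components of $\Omega^\infty\overline R$. We have shown that $X\xrightarrow{u\cdot h}\GL_1^+S_p\to\Omega^{2q}\overline G$ lifts to the fiber. So $u\cdot h-1$ vanishes in the reduced $(\overline R\otimes A)$-cohomology of $X$. Since $\overline R\otimes A=\overline R/p^q$, this is the claim.
\end{proof}

\subsection{A calculation on lens spaces}

Put $k=q(p-1)$. Let $L^m$ be the $m$-skeleton of the standard cell structure on $BC_p$, so that $L^{2k-1}=S^{2k-1}/C_p$. Let $\tau\in\pi^0(BC_p)$ be the transfer of $1$ along the universal cover, and put
$$h=\tau-p\in\widetilde\pi^0(BC_p).$$
We use the same letter for its restriction to any skeleton.

\begin{lemma}\label{norm}
We have $u\cdot h=1+ch$, where $c\in\Z_p$ has valuation $q-1$.
\end{lemma}

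\begin{proof}
The product $u\cdot\tau$ in the cohomology theory of units is the multiplicative transfer of $u$. The map from finite sets to $QS^0$ respects both addition and multiplication \cite{May77}. So this transfer is the class of the $C_p$-set of functions $C_p\to\{1,\dots,u\}$. That set has $u$ fixed points and $(u^p-u)/p$ free orbits. Therefore
$$u\cdot\tau=u+\frac{u^p-u}{p}\,\tau=u^p+\frac{u^p-u}{p}\,h.$$
Dividing by $u^p$ gives the formula with $c=(1-u^{1-p})/p$. Finally, $u^{p-1}-1\equiv(p-1)p^q\pmod{p^{2q}}$, so $c$ has valuation $q-1$.
\end{proof}

\begin{construction}
Let $F=\fib(R\to R')$. It is a $\ku$-module, and it is also the fiber of $\overline R\to\Z_p$. So for a connected pointed complex $X$, we have $\overline R{}^0(X,\ast)\cong\widetilde F^0(X)$. The map $R'\to R\otimes\QQ$ induces a map of $\ku$-modules $F\to\Sigma^{-1}R\otimes\QQ/\Z$. Passing to periodic K-theory gives a natural homomorphism
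$$e\colon\overline R{}^0(X,\ast)\longrightarrow\widetilde K^{-1}(X;\QQ_p/\Z_p).$$
Up to sign, the Bockstein of $e(a)$ is the image of $a$ in $\widetilde K^0(X;\Z_p)$. The homomorphism $e$ is a form of the complex $e$-invariant.
\end{construction}

\begin{lemma}\label{exponent}
If $X$ is a connected finite complex of dimension $\leq 2k-1$, then the image of $e$ is killed by $p^q$.
\end{lemma}

\begin{proof}
The Kronecker pairing and Bott periodicity give an isomorphism
$$\widetilde K^{-1}(X;\QQ_p/\Z_p)\cong\mathrm{Hom}(\widetilde K_{2k-1}(X),\QQ_p/\Z_p).$$
By the bound on the dimension, every class in $\widetilde K_{2k-1}(X)$ comes from some $z\in\widetilde{\ku}_{2k-1}(X)$. For $a\in\widetilde F^0(X)$, the pairing $\langle a,z\rangle$ lies in
$$\pi_{2k-1}F\cong H_{2k}(\ku;\Z_p)/\pi_{2k}R,$$
where we have used $\pi_{2k-1}R=0$. The value $\langle e(a),z\rangle$ is the image of $\langle a,z\rangle$ in $\QQ_p\beta^k/\Z_p\beta^k$, where $\beta$ is the Bott class.

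Adams' integrality theorem \cite[Part III, \S 16]{Ada74} says that the image of $H_{2k}(\ku;\Z_{(p)})$ in $H_{2k}(\ku;\QQ)=\QQ\beta^k$ is generated by $p^{-\lfloor k/(p-1)\rfloor}\beta^k$. In our case this generator is $p^{-q}\beta^k$. So $p^q\langle e(a),z\rangle=0$ for all $z$.
\end{proof}

\begin{lemma}\label{order}
The class $e(h)\in\widetilde K^{-1}(L^{2k-1};\QQ_p/\Z_p)$ has order exactly $p^q$.
\end{lemma}

\begin{proof}
Since $\widetilde K^{-1}(S^{2k};\QQ_p/\Z_p)=0$, restriction from $L^{2k}$ to $L^{2k-1}$ is injective on $\widetilde K^{-1}(-;\QQ_p/\Z_p)$. Since $L^{2k}$ is rationally acyclic, the Bockstein
$$\widetilde K^{-1}(L^{2k};\QQ_p/\Z_p)\to\widetilde K^0(L^{2k};\Z_p)$$
is an isomorphism. It therefore suffices to find the order of the image of $h$ in $\widetilde K^0(L^{2k})$. This image is $\rho-p$, where $\rho$ is the regular representation.

We have $\widetilde K^0(L^{2k})\cong I/I^{k+1}$, where $I$ is the augmentation ideal of the representation ring of $C_p$ \cite{Kam66}. Evaluating characters at a generator identifies $I^j$ with the ideal $(\zeta_p-1)^j$ of $\Z[\zeta_p]$ for $j\geq 1$, and sends $\rho-p$ to $-p$. Hence $p^i(\rho-p)\in I^{k+1}$ if and only if $(i+1)(p-1)\geq q(p-1)+1$. This holds if and only if $i\geq q$.
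\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Take $X=L^{2k-1}$, which has dimension $2q(p-1)-1$. By Proposition \ref{divisible} and Lemma \ref{norm}, the image of $p^{q-1}h$ in $\overline R{}^0(X,\ast)$ is divisible by $p^q$. Lemma \ref{exponent} then gives $p^{q-1}e(h)=0$. This contradicts Lemma \ref{order}.
\end{proof}

\subsection{Aside: the topological Sen operator}

\begin{remark}\label{sen}
When $q=1$, there is a proof of Theorem \ref{upper} using $\THH$. In \cite[\S 3.1]{Dev23} one finds a cofiber sequence
$$\THH(\Z_p)/p\longrightarrow\THH(\FF_p)\xrightarrow{\ \Theta\ }\Sigma^2\THH(\FF_p),\qquad\Theta(\sigma^j)=j\sigma^{j-1}.$$
The class $\sigma^{p-1}$ is not in the image of $\Theta$, so the first term has nonzero homotopy in degree $2p-1$. If $S/p$ were an $\E{1}$-ring, we would have
$$\THH(\FF_p)\simeq\THH(\Z)\otimes\THH(S/p)\simeq\THH(\Z)\otimes_\Z\mathrm{HH}(\FF_p/\Z).$$
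The right-hand side contains $\THH(\Z)/p$ as a summand, while the left-hand side is even. This is a contradiction.

In \cite[\S 3.1]{Dev23}, the factor of $p$ in the formula $\theta^j\mapsto jp\,\theta^{j-1}$ is related to the congruence $\eta_R(v_1)\equiv v_1+pt_1$. The same divisibility of $v_1$ in homology gives the denominator $p^q$ in Lemma \ref{exponent}. The obstruction lies in the stem $2q(p-1)-1$ of $\alpha_q$, which for odd $p$ is the root invariant of $p^q$ \cite{MR93}.
\end{remark}

\section{Relationship to the Cohen--Moore--Neisendorfer map}

\subsection{A retraction at every odd prime}

In \cite[\S 2.2 and \S 3.1]{Dev23}, the values of the Sen operator are matched with the Cohen--Moore--Neisendorfer map, which trades two loops for one factor of $p$. The same rate of exchange appears in the equality $n(p,q)=2q-2$. We make this precise in a form that needs no bound on $q$. Let $p$ be odd, and localize all spheres at $p$.

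\begin{recall}\label{cmn}
For every $j\geq 1$, the $p$th power map on $\Omega^2S^{2j+1}$ factors up to homotopy through the double suspension $S^{2j-1}\to\Omega^2S^{2j+1}$. This is due to Cohen--Moore--Neisendorfer \cite{CMN79} for $p\geq 5$, and to Neisendorfer \cite{Nei81} for $p=3$. By induction, the $p^m$th power map on $\Omega^{2m}S^{2m+1}$ factors through the inclusion of $S^1$ for every $m\geq 1$.
\end{recall}

\begin{prop}\label{retract}
For odd $p$ and every $q\geq 1$, there are an $\E{2q-1}$-ring $B$ and unital maps $S/p^q\to B\to S/p^q$ whose composite is an equivalence.
\end{prop}

\begin{proof}
For $w\in1+p\Z_p$ and $m\geq 0$, let
$$\xi^m_w\colon\Omega^mS^{m+1}\to B\GL_1^+S_p$$
be the $m$-fold looping of the map $S^{m+1}\to B^{m+1}\GL_1^+S_p$ representing $w$. Let $u=1+p^q$, and let $B$ be the Thom spectrum of $\xi_u^{2q-1}$. It is an $\E{2q-1}$-ring \cite{ACB19}. The Thom spectrum of $\xi_u^0$ is $S_p/(u-1)=S/p^q$. It therefore suffices to show that $\xi_u^{2q-1}$ factors through a retraction onto $S^1$.

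First, the suspension and the looped Whitehead square give an equivalence $S^{2q-1}\times\Omega S^{4q-1}\simeq\Omega S^{2q}$. The Whitehead square maps to zero in the infinite loop space $B^{2q}\GL_1^+S_p$. Hence $\xi_u^{2q-1}$ factors as a retraction onto $\Omega^{2q-2}S^{2q-1}$ followed by $\xi_u^{2q-2}$. If $q=1$, we are done.

Otherwise, put $m=q-1$ and choose $w\in1+p\Z_p$ with $w^{p^m}=u$. Since $\xi_w^{2m}$ is a loop map, $\xi_u^{2m}$ is its composite with the $p^m$th power map of $\Omega^{2m}S^{2m+1}$. By Recollection \ref{cmn}, $\xi_u^{2m}$ factors through some map $\Omega^{2m}S^{2m+1}\to S^1$. The localized circle is a $K(\Z_{(p)},1)$, so any such map factors through the first Postnikov section of the source. That Postnikov section is a retraction onto $S^1$.
\end{proof}

\begin{remark}
Proposition \ref{retract} supplies maps
$$\E{2q-1}(r)_+\otimes_{\Sigma_r}(S/p^q)^{\otimes r}\to S/p^q$$
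in every arity $r$, compatible with the unit. It does not supply the homotopies relating their composites. By Theorem \ref{upper}, such homotopies cannot be chosen coherently for $\E{2q-1}$. By Theorem \ref{lower}, a coherent $\E{2q-2}$-structure does exist when $q\leq p-2$. Whether one exists for $q\geq p-1$ remains open.
\end{remark}

\end{document}
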